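\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}}
{\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}}

\newcommand{\im}{\mathsf{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ep}{\epsilon}
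\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Pf}{\operatorname{Pf}}

\title{Exact large deviations for the open KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the KPZ equation on an interval of length $L$ with Neumann boundary parameters $u$ and $v$. Its stationary measures are known, while the available formulas for the large deviations and higher cumulants of its height rest on non-rigorous methods.

We determine $\Lambda(n)=\lim_{t\to\infty}t^{-1}\log\E[e^{nh_t(x)}]$ for every real $n$ and all $u,v,L$. The answer is expressed through the leading eigenvalue of the transfer operator of a Gibbsian line ensemble whose curves interact in pairs at both ends of the interval. This yields a full large deviation principle and the growth rate of every cumulant. For $u,v>0$ we compute the eigenvalue and prove the integral equation predicted by Barraquand and Le Doussal. We obtain the same results on the circle, where the problem goes back to Brunet and Derrida. The main tool is an exact intertwining: placing one Gibbsian curve above a solution with parameters $(u,v)$ produces a solution with parameters $(-u,-v)$.
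\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{S1}

\subsection{The open KPZ equation}\label{S1.1}
Fix $L>0$ and $u,v\in\R$, and let $\xi$ be a space-time white noise on $[0,\infty)\times[0,L]$. Consider the stochastic heat equation with Robin boundary conditions
\begin{equation}\label{Eq.SHE}
\partial_tZ=\tfrac12\partial_x^2Z+Z\xi,\qquad \partial_xZ_t(0)=(u-\tfrac12)Z_t(0),\qquad \partial_xZ_t(L)=-(v-\tfrac12)Z_t(L),
\end{equation}
started from a positive continuous function. The height $h_t=\log Z_t$ is the Cole--Hopf solution of the {\em open KPZ equation} \cite{CS18,Par19}. It is the free energy of a continuum directed polymer in a strip. Each side of the strip is a positive-temperature version of the diagonal in half-space last passage percolation (LPP). A positive parameter corresponds to a subcritical diagonal $c<1$, and a negative one to a supercritical diagonal $c>1$. The large-time statistics of the height are encoded by
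\begin{equation}\label{Eq.DefLambda}
\Lambda(n)=\lim_{t\to\infty}\frac1t\log\E\big[e^{nh_t(x)}\big],\qquad n\in\R.
\end{equation}

{\bf Zero temperature.} Half-space geometric LPP is the top curve of a line ensemble with a Pfaffian structure. Das, Dimitrov and Yang \cite{DDY26} showed that for $c\ne1$ its curves are pinned in pairs at the boundary, and that they converge to the pinned half-space Airy line ensemble of \cite{DSY26}, after removing the top curve if $c>1$. Their treatment of $c>1$ uses the observation that removing the top curve turns $c$ into $1/c$. With two boundaries, the analogue of $\Lambda$ for TASEP was found by Lazarescu and Mallick \cite{LM11}; see also \cite{CN18}. The periodic case is due to Derrida and Lebowitz \cite{DL98}.

{\bf Positive temperature.} The line ensembles and their pair interaction persist at positive temperature \cite{BCD24,DS25}, but as \cite[Section 1.4]{DDY26} points out, usable exact formulas are scarce. For the open KPZ equation the known rigorous formulas concern the stationary measures \cite{CK24,BKWW23}; see also \cite{BLD22,BCY24}. When $n$ is a positive integer, $-\Lambda(n)$ is the ground state energy of $n$ attracting bosons. These values do not by themselves give the cumulants, which depend on $\Lambda$ near $0$, or the lower tail, which depends on $n<0$. Brunet and Derrida \cite{BD00} used the replica method to compute cumulants on the circle. Barraquand and Le Doussal \cite{BLD25} treated the interval, both by replicas and by a formal limit of the formulas for open ASEP in \cite{GLMV12,LP14}. They predicted that $\Lambda$ is determined by a nonlinear integral equation. To our knowledge this prediction has not been proved.

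{\bf Our aim} is to determine $\Lambda$ on the whole real line for all parameters, and to prove this integral equation. We start from an exact positive-temperature form of the passage from $c$ to $1/c$.

\subsection{Main results}\label{S1.2}
Let $\mathcal C$ be the space of continuous functions on $[0,L]$ that vanish at $0$, and let $\mathbf P$ be the Wiener measure on $\mathcal C$.

\begin{definition}\label{Def.Transfer}
Put $\mm(dh)=e^{-vh(L)}\mathbf P(dh)$. For $n\in\R$, let $\sA_n$ and $\sB_n$ be the operators on $L^2(\mm)$ with kernels
\begin{equation}\label{Eq.AB}
\sA_n(h,a)=\Big(\int_0^Le^{h(x)+a(x)}dx\Big)^{n},\qquad \sB_n(h,a)=\Big(\int_0^Le^{-h(x)-a(x)}dx\Big)^{n-u-v}.
\end{equation}
These kernels are symmetric, strictly positive and Hilbert--Schmidt. By Jentzsch's theorem \cite[Chapter V]{Sch74}, the spectral radius $\rho(n)=\rho(n,L)$ of $\sB_n\sA_n$ is a positive, algebraically simple eigenvalue with a positive eigenfunction $\varphi_n$. We normalize it so that $\pi_n=\varphi_n\mm$ is a probability measure.
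\end{definition}

Throughout the paper we write
\[
p(y)=y^3/6-y/24,\qquad \kappa=p(u)+p(v),\qquad \tilde n=n-u-v .
\]

\begin{theorem}\label{Thm.Main}
Fix $L>0$ and $u,v\in\R$. There is a real-analytic function $\Lambda=\Lambda_{u,v}$ on $\R$ with the following properties.
\begin{enumerate}
\item[(a)] For every continuous $h_0$, every $x\in[0,L]$ and every $n\in\R$, we have $\log\E[e^{nh_t(x)}]=t\Lambda(n)+O(1)$ as $t\to\infty$. The variables $h_t(x)/t$ satisfy a large deviation principle with speed $t$ and rate function $y\mapsto\sup_n(ny-\Lambda(n))$. For each $k\geq1$, the $k$-th cumulant of $h_t(x)$ equals $t\Lambda^{(k)}(0)+O(1)$.
\item[(b)] We have $\Lambda(0)=0$ and
\begin{equation}\label{Eq.Main}
\Lambda'(n)=-\frac1{24}+\frac12\,\partial_L\log\rho(n,L)\qquad\text{for all }n\in\R.
\end{equation}
\item[(c)] If $h_0$ has law $\pi_n$, then for all $t\ge0$ and all measurable $G\geq0$,
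\[
\E\big[e^{nh_t(0)}G(h_t-h_t(0))\big]=e^{t\Lambda(n)}\int G\,d\pi_n .
\]
\item[(d)] We have $\Lambda_{u,v}(n)=\Lambda_{-u,-v}(n-u-v)+p(u)+p(v)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The kernel $\sA_0$ is constant, so $\varphi_0$ is proportional to $\sB_01$. Part (c) at $n=0$ is therefore the known two-layer description of the stationary measure, which we do not assume. For $n\neq0$ the measure $\pi_n$ involves infinitely many layers.
\end{remark}

We next compute $\rho$. The formula uses the following functions of $\lambda\in\R$.

\begin{definition}\label{Def.Psi}
For $u,v>0$, set
\[
\Psi(\lambda)=e^{-L\lambda^2}\left|\frac{\Gamma(u+\im\lambda)\Gamma(v+\im\lambda)}{\Gamma(2\im\lambda)}\right|^2,\qquad \kk(\lambda)=2\Real\frac{\Gamma'(1+\im\lambda)}{\Gamma(1+\im\lambda)} .
\]
We write $[F]=\int_\R F(\lambda)\frac{d\lambda}{2\pi}$ and $(\kk*F)(\lambda)=\int_\R\kk(\lambda-\lambda')F(\lambda')\frac{d\lambda'}{2\pi}$.
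\end{definition}

\begin{theorem}\label{Thm.TBA}
Let $u,v>0$. For each $s>0$ there is a unique pair $(z,U)$, with $z>0$, $U\geq0$ and $[|\lambda|U]<\infty$, such that
\begin{equation}\label{Eq.TBA}
U=\tfrac12\log\big(1+z\,\Psi\, e^{2\kk*U}\big),\qquad [U]=s .
\end{equation}
This solution is analytic in $s$. For some $s_*>0$ it continues analytically to $s>-s_*$, with $(z,U)=(0,0)$ at $s=0$. For all $s>-s_*$,
\begin{equation}\label{Eq.TBAFormula}
\Lambda(-s)=\frac{s}{24}+\frac12\,[\lambda^2U],\qquad z=\frac{1}{\Gamma(s)\,\Gamma(s+u+v)\,\rho(-s)} .
\end{equation}
\end{theorem}

\begin{remark}
Up to notation, \eqref{Eq.TBA} and the first formula in \eqref{Eq.TBAFormula} form the prediction of \cite{BLD25}. Expanding in $z$ expresses each $\Lambda^{(k)}(0)$ through finitely many integrals. For instance,
\[
\Lambda'(0)=-\frac1{24}+\frac12\partial_L\log[\Psi],\qquad \Lambda''(0)=\partial_L\,\frac{\frac12[\Psi^2]-[\Psi\,(\kk*\Psi)]}{[\Psi]^2}.
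\]
\end{remark}

For a long interval the dependence on $u,v>0$ disappears. Define $\Phi$ on $[0,\infty)$ by
\begin{equation}\label{Eq.LM}
\sigma=\frac1{4\pi}\int_\R\log\big(1+\zeta y^2e^{-y^2}\big)dy,\qquad \Phi(\sigma)=\frac1{8\pi}\int_\R y^2\log\big(1+\zeta y^2e^{-y^2}\big)dy,\qquad\zeta\geq0 .
\end{equation}
Up to scaling, this is the function found in \cite{LM11} for the maximal current phase of TASEP.

\begin{corollary}\label{Cor.LargeL}
Fix $u,v>0$. As $L\to\infty$, the function $\sigma\mapsto L^{3/2}\Lambda(-\sigma L^{-1/2})-L\sigma/24$ converges to $\Phi$ locally uniformly on $[0,\infty)$, together with all derivatives. In particular, $L^{(3-k)/2}\Lambda^{(k)}(0)\to(-1)^k\Phi^{(k)}(0)$ for each $k\geq2$.
\end{corollary}

Our last result concerns the equation with periodic boundary conditions.

\begin{theorem}\label{Thm.Periodic}
Consider the KPZ equation on $\R/L\mathbb Z$. In Definition \ref{Def.Transfer}, take $u=v=0$ and let $\mm$ be $(2\pi L)^{-1/2}$ times the law of the Brownian bridge on $[0,L]$. Then parts (a)--(c) of Theorem \ref{Thm.Main} hold. Theorem \ref{Thm.TBA} also holds, with the first equation in \eqref{Eq.TBA} and the second formula in \eqref{Eq.TBAFormula} replaced by
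\[
U=\log\big(1+z\,e^{-L\lambda^2/2+\kk*U}\big),\qquad z=\frac1{\Gamma(s)\,\rho(-s)^{1/2}} .
\]
\end{theorem}

\begin{remark}
In the periodic case the expansion gives $\Lambda'(0)=-\frac1{24}-\frac1{2L}$ and $\Lambda''(0)=L^{-2}\int_0^\infty t^2e^{-t^2/L}\coth(t/2)\,dt$, in agreement with \cite{BD00}.
\end{remark}

\subsection{Key ideas and paper outline}\label{S1.3}
The argument has three parts:
\begin{enumerate}
\item[I.] Find an explicit compact operator that commutes with the dynamics.
\item[II.] Relate the eigenvalues of the two commuting operators.
\item[III.] Compute the eigenvalue of the explicit operator.
\end{enumerate}

Section \ref{S2} carries out the first part. We take the partition function $D(f,g)$ of a single curve of a KPZ line ensemble, placed between a floor $\log f$ and a ceiling $-\log g$. Let the floor evolve with parameters $(u,v)$, or let the ceiling evolve with parameters $(-u,-v)$. The two resulting changes in $D$ differ by the integral of an $x$-derivative, and the boundary terms give $\kappa D$. Consequently, adding one curve intertwines the two equations, and adding a pair of curves commutes with the dynamics. The operator that adds a pair is $\sB_n\sA_n$.

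For the second part we repeat the computation with a small area tilt on the curve. The tilt changes the exponent $n$, and the error that it creates in the intertwining is the derivative of the partition function with respect to $L$. This gives \eqref{Eq.Main} in Section \ref{S3}.

For the third part we consider a stack of $k$ curves in which the exponent $n$ changes slowly from one curve to the next. Its free energy is an integral of $\log\rho(n)$. On the other hand, its partition function is an explicit $k$-fold integral, by the Whittaker transform. This integral is a mean-field perturbation of a Pfaffian model. Section \ref{S4} derives both descriptions, and Section \ref{S5} compares them. Section \ref{S6} treats the circle.

\subsection{Related works and future directions}\label{S1.4}
Non-integer moments were previously analyzed in infinite volume, where one has determinantal or Pfaffian formulas; see \cite{DT21} for the line and \cite{Lin21} for the critical half-line. In finite volume, Gaussian fluctuations and their variance were studied in \cite{GK24,DGK23}, and ergodicity in \cite{Par22}. Formula \eqref{Eq.Main} at $n=0$ was found by Barraquand \cite{Bar24}. Recent work on zero-temperature limits in restricted geometries includes \cite{DZ26,BLL26,ACS26}.

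Several of our ideas have predecessors. The two-layer Gibbs measures of \cite{BCY24} are the case $n=0$ of our operator. Intertwinings that add a curve appear in \cite{OC12}, and commuting integral operators for the Toda chain go back to \cite{PG92}. Stationary measures have been approached by Gaussian integration by parts in \cite{GQ24} and by time reversal in \cite{DGR25}. The use of a slowly increasing pressure is taken from Spohn's work on the classical Toda chain \cite{Spo20}; see also \cite{GM22}. That integrals such as \eqref{Eq.Integral} lead to equations such as \eqref{Eq.TBA} was argued by Nekrasov and Shatashvili \cite{NS10}.

We prove the integral equation for $u,v>0$ and $n<s_*$. Outside this range, $\Lambda$ is given by \eqref{Eq.Main}, and a form of \eqref{Eq.TBA} with deformed contours remains to be worked out. We do not obtain the law of $h_t$ at finite times. Since all eigenspaces of $\sB_n\sA_n$ with nonzero eigenvalue should be preserved by the dynamics, the lower eigenvalues are a natural route to that question.

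\section{Adding a curve to the KPZ equation}\label{S2}
This section establishes the intertwining relation, Proposition \ref{Prop.Intertwine}. A tilde on a process or an operator indicates that $(u,v,n)$ is replaced by $(-u,-v,\tilde n)$.

\subsection{Preliminaries}\label{S2.1}
Write $\ip fg=\int_0^Lfg$, and let $\|\cdot\|$ be the supremum norm. Let $C_+$ be the set of strictly positive continuous functions on $[0,L]$, and put $|f|_*=e^{\|\log f\|}$. A function on $C_+$ is {\em tempered} if it is bounded by $C|f|_*^C$ for some $C$. We use the same word for functions of several arguments, and for functions of $h=\log f$.

Let $Z^f_t$ be the mild solution of \eqref{Eq.SHE} with $Z_0=f$. We use the following standard facts; see \cite{Wal86,Mue91,CS18,Par19,Par22}.
\begin{enumerate}
\item[(S1)] For continuous $f$, the solution is continuous on $[0,\infty)\times[0,L]$, linear in $f$, and non-negative if $f\geq0$. It has the strong Markov property.
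\item[(S2)] If $\chi\in C^2$ satisfies the boundary conditions in \eqref{Eq.SHE}, then $\ip{Z_t}{\chi}-\frac12\int_0^t\ip{Z_r}{\chi''}dr$ is a continuous martingale with quadratic variation $\int_0^t\ip{Z_r^2}{\chi^2}dr$.
\item[(S3)] The variables $\ip{Z_t^f}{g}$ and $\ip f{Z^g_t}$ have the same law.
\item[(S4)] We have $Z_1^f=\cG f$, where $\cG$ is a random integral operator whose kernel is a.s.\ continuous and strictly positive on $[0,L]^2$. Its transpose $\cG^*$ has the same law as $\cG$.
\end{enumerate}
Fact (S4) is needed only for the statement about cumulants.

\begin{lemma}\label{Lem.Moments}
For all $T,m>0$ there is $C$ such that $\E\big[\sup_{t\le T}|Z_t^f|_*^m\big]\le C|f|_*^m$ for all $f\in C_+$.
\end{lemma}
\begin{proof}
We follow the restarting argument of \cite{Mue91}. By (S1) we may take $f=1$. Set $\tau_0=0$. Let $\tau_{j+1}$ be the first time at which the solution restarted from the constant $1$ at time $\tau_j$ takes a value outside $(1/2,2)$. The increments $\tau_{j+1}-\tau_j$ are i.i.d.\ and positive, and (S1) gives $|Z^1_t|_*\le2^j$ for $t\le\tau_j$. We have $\mathbb P(\tau_j\le T)\le e^{\theta T}(\E e^{-\theta\tau_1})^j$ for all $\theta>0$. The lemma follows on choosing $\theta$ so large that $\E e^{-\theta\tau_1}<2^{-m}$.
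\end{proof}

\subsection{A generator identity}\label{S2.2}
Let $\WW$ be the infinite measure on $C([0,L])$ under which $b=y+B$, where $y$ is distributed by Lebesgue measure and $B$ has law $\mathbf P$.

\begin{definition}\label{Def.D}
Fix $\ep\in\R$ and $f,g\in C_+$. For a piecewise continuous function $b$, set
\[
\cE(b)=\exp\big(ub(0)+vb(L)+\ep\ip1b-\ip f{e^{-b}}-\ip g{e^b}\big),\qquad D(f,g)=\int\cE\,d\WW .
\]
For $j\in\mathbb Z$, $x\in(0,L)$ and $r\in\R$, set
\[
\Theta_j(x,r)=\int e^{jb(x)}\,\cE\big(b+r\mathbf 1_{(x,L]}\big)\,\WW(db),
\]
and extend $\Theta_j$ to $x\in\{0,L\}$ by continuity. A prime denotes $\partial_x$, and $\partial$ denotes $\partial_r$.
\end{definition}

The integral over $y$ converges doubly exponentially at both ends, and it is bounded by a power of $|f|_*|g|_*e^{\|B\|+|r|}$. Hence each $\partial^i\Theta_j$ is continuous in $(x,r,f,g)$, and is tempered in $(f,g)$ uniformly for bounded $r$. This also justifies the differentiations under the integral sign below. Note that $\Theta_0(x,0)=D$.

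\begin{lemma}\label{Lem.ODE}
We have
\begin{equation}\label{Eq.ODE}
\Theta_j'=\big(\tfrac12j^2+j\partial-\ep r\big)\Theta_j+(e^{-r}-1)f\,\Theta_{j-1}+(e^r-1)g\,\Theta_{j+1},
\end{equation}
\begin{equation}\label{Eq.BC}
\Theta_j(0,r)=e^{-(u+j)r}\Theta_j(0,0),\qquad\Theta_j(L,r)=e^{vr}\Theta_j(L,0).
\end{equation}
\end{lemma}
\begin{proof}
By the Cameron--Martin formula,
\[
\Theta_j(x,r)=e^{j^2x/2}\int e^{jb(0)}\,\cE\big(b+j\min(\cdot,x)+r\mathbf 1_{(x,L]}\big)\,\WW(db).
\]
On $[0,x]$ the shifted path does not depend on $x$, and on $(x,L]$ it equals $b+jx+r$. Differentiating in $x$ thus gives $(\frac12j^2+j\partial)\Theta_j$, plus a term from moving the jump. If $c$ is the value of the shifted path just to the left of $x$, this term inserts the factor $-\ep r+(e^{-r}-1)f(x)e^{-c}+(e^r-1)g(x)e^c$. Undoing the Cameron--Martin shift gives \eqref{Eq.ODE}. The first identity in \eqref{Eq.BC} follows from the translation invariance of $\WW$, and the second is immediate.
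\end{proof}

In the rest of Sections \ref{S2} and \ref{S3}, all functions $\partial^i\Theta_j$ are evaluated at $r=0$. Define
\begin{equation}\label{Eq.Gens}
\cL_1D=\frac12\int_0^L\big(f^2\Theta_{-2}-f\Theta_{-1}''\big)dx,\qquad \cL_2D=\frac12\int_0^L\big(g^2\Theta_{2}-g\Theta_{1}''\big)dx,
\end{equation}
\begin{equation}\label{Eq.R}
R=\frac12\int_0^L\big(\partial^2\Theta_0-f\Theta_{-1}-g\Theta_1\big)dx-\frac{L}{24}D .
\end{equation}

\begin{lemma}\label{Lem.Generator}
The functions $\Theta_{-1}$ and $\Theta_1$ are $C^2$ in $x$. They satisfy the boundary conditions in \eqref{Eq.SHE} with parameters $(u,v)$ and $(-u,-v)$, respectively. Moreover,
\begin{equation}\label{Eq.Key}
\cL_1D-\cL_2D=\kappa D+\ep R .
\end{equation}
\end{lemma}
\begin{proof}
At $r=0$, equation \eqref{Eq.ODE} reads $\Theta_{\pm1}'=(\frac12\pm\partial)\Theta_{\pm1}$. Together with \eqref{Eq.BC}, this gives the boundary conditions. Applying $\frac12\pm\partial$ to \eqref{Eq.ODE} and then setting $r=0$, we find
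\begin{equation}\label{Eq.Second}
\begin{split}
\Theta_{-1}''&=(\partial-\tfrac12)^2\Theta_{-1}+\ep\Theta_{-1}+f\Theta_{-2}-gD,\\
\Theta_{1}''&=(\partial+\tfrac12)^2\Theta_{1}-\ep\Theta_{1}+g\Theta_{2}-fD .
\end{split}
\end{equation}
Substituting in \eqref{Eq.Gens}, we obtain
\[
\cL_1D-\cL_2D=\int_0^LH\,dx-\frac\ep2\int_0^L(f\Theta_{-1}+g\Theta_1)dx,\qquad H=\tfrac12g(\partial+\tfrac12)^2\Theta_1-\tfrac12f(\partial-\tfrac12)^2\Theta_{-1}.
\]
Now apply $p(\partial)$ to \eqref{Eq.ODE} with $j=0$, and set $r=0$. Since $p(y\pm1)-p(y)=\pm\frac12(y\pm\frac12)^2$ and $p'(y)=\frac12y^2-\frac1{24}$, the result is
\[
(p(\partial)\Theta_0)'=H-\ep\big(\tfrac12\partial^2-\tfrac1{24}\big)\Theta_0 .
\]
By \eqref{Eq.BC}, the left side integrates over $[0,L]$ to $(p(v)-p(-u))D=\kappa D$. This proves \eqref{Eq.Key}.
\end{proof}

\begin{lemma}\label{Lem.Dynkin}
For all $t\geq0$,
\[
\E D(Z^f_t,g)=D(f,g)+\int_0^t\E\,\cL_1D(Z_\tau^f,g)\,d\tau,\qquad \E D(f,\tilde Z^g_t)=D(f,g)+\int_0^t\E\,\cL_2D(f,\tilde Z^g_\tau)\,d\tau .
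\]
\end{lemma}
\begin{proof}
The two identities have the same proof, so we treat the first. Let $P_\delta$ be the Robin heat semigroup, and put $Z^\delta_t=P_\delta Z^f_t$. Apply (S2) with $\chi=P_\delta e^{-b}$, together with It\^o's formula, to get
\[
\frac d{dt}\E\, e^{-\ip{Z_t^\delta}{e^{-b}}}=\frac12\E\Big[\Big(\ip{Z_t^2}{(P_\delta e^{-b})^2}-\ip{(Z^\delta_t)''}{e^{-b}}\Big)e^{-\ip{Z_t^\delta}{e^{-b}}}\Big].
\]
Multiply by the remaining factors of $\cE(b)$ and integrate in $b$ and $t$. The term with the second derivative becomes $\ip{(Z_t^\delta)''}{\Theta_{-1}}$, where $\Theta_{-1}$ is computed with $Z^\delta_t$ in place of $f$. Both functions satisfy the same Robin conditions, so this equals $\ip{Z_t^\delta}{\Theta_{-1}''}$. As $\delta\to0$ we have $P_\delta\chi\to\chi$ uniformly for each continuous $\chi$, and $|P_\delta1|_*$ stays bounded. By \eqref{Eq.Second}, all integrands are continuous and tempered. Lemma \ref{Lem.Moments} and dominated convergence complete the proof.
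\end{proof}

\subsection{The intertwining}\label{S2.3}
Call a measure $\pi$ on $\mathcal C$ {\em admissible} if $\int e^{m\|h\|}\pi(dh)<\infty$ for all $m$. Fix $n\in\R$. For admissible $\pi$, define measures $\pi T_t$ and $\cQ\pi$ on $\mathcal C$ by
\begin{align*}
\int G\,d(\pi T_t)&=\int\E\big[e^{nh_t(0)}G(h_t-h_t(0))\,\big|\,h_0=h\big]\,\pi(dh),\\
\cQ\pi(db)&=\Big(\int\ip{e^h}{e^{-b}}^n\pi(dh)\Big)e^{vb(L)}\,\mathbf P(db).
\end{align*}
Both are admissible, the first by Lemma \ref{Lem.Moments}. We also let $\pi^{[n]}$ be the image of $e^{-ny}dy\,\pi(dh)$ under $(y,h)\mapsto y+h$. The equation commutes with adding constants to $h$, so a translation in $y$ shows that
\begin{equation}\label{Eq.Lift}
\text{the KPZ equation, run for time $t$, maps $\pi^{[n]}$ to $(\pi T_t)^{[n]}$.}
\end{equation}

\begin{proposition}\label{Prop.Intertwine}
For all $n\in\R$, $t\geq0$ and admissible $\pi$, we have $\cQ(\pi T_t)=e^{\kappa t}(\cQ\pi)\tilde T_t$.
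\end{proposition}
\begin{proof}
Take $\ep=0$, and let $Z^f$ and $\tilde Z^g$ be independent. By Lemmas \ref{Lem.Generator} and \ref{Lem.Dynkin}, the function $J(t,t')=\E D(Z_t^f,\tilde Z^g_{t'})$ is $C^1$ and satisfies $\partial_tJ-\partial_{t'}J=\kappa J$. Hence $J(t,0)=e^{\kappa t}J(0,t)$.

Put $\WW_{u,v}(db)=e^{ub(0)+vb(L)}\WW(db)$, and let $\tilde h_t^b$ be the solution with parameters $(-u,-v)$ started from $b$. Replace $f$ by $\theta f$ in the last identity, and use (S3) on its right side. This shows that
\begin{equation}\label{Eq.Reversal}
\int\E\,F\big(\ip{Z^f_t}{e^{-b}},b\big)\,\WW_{u,v}(db)=e^{\kappa t}\int\E\,F\big(\ip f{e^{-b}},\tilde h_t^b\big)\,\WW_{u,v}(db)
\end{equation}
for $F(y,b)=\exp(-\theta y-\ip g{e^b})$ with $\theta>0$ and $g\in C_+$, and that both sides are then finite. These functions are strictly positive, are closed under products, and generate the Borel $\sigma$-algebra of $(0,\infty)\times C([0,L])$. We weight both sides by one of them and apply the monotone class theorem. Thus \eqref{Eq.Reversal} holds for all measurable $F\geq0$.

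Finally, take $F(y,b)=y^nG(b)$ and $f=e^h$, and integrate against $\pi(dh)$. The left side becomes the integral of $G$ against $(\cQ(\pi T_t))^{[\tilde n]}$. On the right side, the initial condition $b$ is distributed by $(\cQ\pi)^{[\tilde n]}$. The proposition follows from \eqref{Eq.Lift} for the parameters $(-u,-v,\tilde n)$.
\end{proof}

\section{Proof of Theorem \ref{Thm.Main}}\label{S3}
We construct $\Lambda$ in Section \ref{S3.1}, prove \eqref{Eq.Main} in Section \ref{S3.2}, and treat the cumulants in Section \ref{S3.3}.

\subsection{Eigenmeasures}\label{S3.1}
The substitution $a=-b$ shows that $\tilde\cQ\cQ(\varphi\mm)=(\sB_n\sA_n\varphi)\mm$. Apply Proposition \ref{Prop.Intertwine} twice. Since $p$ is odd, the two exponential factors cancel, and $\tilde\cQ\cQ$ commutes with $T_t$.

The measure $\pi_n$ is admissible because $\varphi_n\in L^2(\mm)$. Therefore $\mu=\pi_nT_t$ is admissible and satisfies $\tilde\cQ\cQ\mu=\rho(n)\mu$. The left side has a tempered density with respect to $\mm$, so $\mu$ has a density in $L^2(\mm)$. As $\rho(n)$ is simple, $\mu$ is a multiple of $\pi_n$. The multiple is positive, continuous and multiplicative in $t$, so it equals $e^{t\Lambda(n)}$ for some $\Lambda(n)\in\R$. This proves (c), and clearly $\Lambda(0)=0$.

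The kernels \eqref{Eq.AB} are entire in $n$ in the Hilbert--Schmidt norm. By the perturbation theory of simple eigenvalues \cite{Kato}, $\rho(n)$ and $\varphi_n\in L^2(\mm)$ are real-analytic. We have
\[
e^{\Lambda(n)}=\int\varphi_n(h)\,\E\big[e^{nh_1(0)}\,\big|\,h_0=h\big]\,\mm(dh).
\]
By Lemma \ref{Lem.Moments}, the second factor is an entire $L^2(\mm)$-valued function of $n$. Hence $\Lambda$ is real-analytic.

Taking $G(h)=e^{nh(x)}$ in (c) gives
\[
\int\E\big[Z_t^{e^h}(x)^n\big]\pi_n(dh)=e^{t\Lambda(n)}\int e^{nh(x)}\pi_n(dh).
\]
By (S1) we have $|Z_t^{e^h}/Z_t^f|_*\le e^{\|h\|}|f|_*$. Since $\pi_n$ is admissible, $e^{-t\Lambda(n)}\E[Z^f_t(x)^n]$ is bounded above and below by positive constants. This is the first claim in (a). As $\Lambda$ is finite and differentiable on $\R$, the large deviation principle follows from the G\"artner--Ellis theorem \cite{DZ98}. By Proposition \ref{Prop.Intertwine},
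\begin{equation}\label{Eq.TildeEigen}
(\cQ\pi_n)\tilde T_t=e^{t(\Lambda(n)-\kappa)}\cQ\pi_n .
\end{equation}
The preceding comparison, applied to $\cQ\pi_n$, therefore gives (d).

\subsection{The derivative of $\Lambda$}\label{S3.2}
Write $\varphi=\varphi_n$ and $\psi=\sA_n\varphi$, so that $\sB_n\psi=\rho(n)\varphi$. These two integral formulas define $\psi$ and $\varphi$ at every point of $\mathcal C$. For $c>0$, set
\[
J(c)=\int e^{-v\sqrt c\,h(L)}\,\varphi(\sqrt c\,h)\,\psi(\sqrt c\,h)\,\mathbf P(dh).
\]
In two steps, we express both sides of \eqref{Eq.Main} through $J$.\smallskip

{\bf Step 1.} By Brownian scaling, replacing $L$ by $cL$ multiplies $\sB_n\sA_n$ by $c^{n+\tilde n}$. It also multiplies by $\sqrt c$ each path in the kernels and in the weight $e^{-vh(L)}$. The resulting operator on $L^2(\mathbf P)$ is $C^1$ in $c$, and its derivative is entire in $n$. First-order perturbation theory then shows that $\partial_L\rho$ exists and is real-analytic in $n$.

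The right and left eigenfunctions of $\sB_n\sA_n$ on $L^2(\mm)$ are $\varphi$ and $\psi$. Writing $M(h)=e^{-vh(L)}$, we see that $J(1)\,L\partial_L\rho$ is the derivative at $c=1$ of
\[
c^{n+\tilde n}\int\psi(h)M(h)\,\sB_n(\sqrt c\,h,\sqrt c\,a)M(\sqrt c\,a)\,\sA_n(\sqrt c\,a,\sqrt c\,h')M(\sqrt c\,h')\,\varphi(h')\,\mathbf P^{\otimes3}(dh,da,dh').
\]
The derivative through $a$ contributes $\rho J'(1)$. The derivatives through $h$ and $h'$ together contribute $\rho J'(1)$ as well. Hence
\begin{equation}\label{Eq.HF}
L\,\partial_L\log\rho(n,L)=n+\tilde n+2J'(1)/J(1).
\end{equation}

{\bf Step 2.} Both sides of \eqref{Eq.Main} are analytic, so we may assume that $n<0$ and $\tilde n<0$. Take a small $\ep>0$ in Definition \ref{Def.D}. Let $\nu$ be the measure $\cQ\pi_{n}$ from \eqref{Eq.TildeEigen}, with $n$ replaced by $n-\ep L$. For a function $F(f,g)$, put
\[
\av F=\iint F(e^h,e^a)\,\pi_n^{[n]}(dh)\,\nu(da).
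\]
By \eqref{Eq.Second}, each of $D$, $\cL_1D$, $\cL_2D$ and $R$ is the $\WW$-integral of $\cE$ times a factor bounded by a polynomial in $\|fe^{-b}\|$ and $\|ge^b\|$. The integrals over $h(0)$ and $b(0)$ are Gamma integrals with the positive exponents $-n$ and $-\tilde n+\ep L$. What remains is tempered. Hence $\av\cdot$ converges absolutely for these four functions.

Integrate the first identity of Lemma \ref{Lem.Dynkin}, use \eqref{Eq.Lift} and (c), and differentiate at $t=0$. This gives $\av{\cL_1D}=\Lambda(n)\av D$. After integration against $\pi_n^{[n]}$, the functions $D$ and $\cL_2D$ are homogeneous in $g$ of degree $\tilde n-\ep L$. The second identity of Lemma \ref{Lem.Dynkin} and \eqref{Eq.TildeEigen} therefore give $\av{\cL_2D}=(\Lambda(n-\ep L)-\kappa)\av D$. By \eqref{Eq.Key},
\[
\big(\Lambda(n)-\Lambda(n-\ep L)\big)\av D=\ep\av R .
\]
We divide by $\ep$ and let $\ep\to0$, using the continuity of $n\mapsto\varphi_n$. This yields $L\Lambda'(n)\av D=\av R$ at $\ep=0$.

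It remains to evaluate the terms in \eqref{Eq.R} at $\ep=0$. Inserting $\ip f{e^{-b}}$ or $\ip g{e^b}$ raises the exponent of the corresponding Gamma integral by one, so
\[
\av{\ip f{\Theta_{-1}}}=-n\av D,\qquad\av{\ip g{\Theta_1}}=-\tilde n\av D .
\]
The covariance of $B$ is $\int_0^L\mathbf 1_{(x,L]}\otimes\mathbf 1_{(x,L]}\,dx$. Gaussian integration by parts thus gives
\begin{equation}\label{Eq.Interp}
\frac12\int_0^L\partial^2\Theta_0\,dx=\frac d{dc}D_c\Big|_{c=1},\qquad D_c=\int_\R dy\int\cE(y+\sqrt c\,B)\,\mathbf P(dB).
\end{equation}
We have $\int\ip{e^h}{e^{-B}}^n\pi_n(dh)=\psi(-B)$ and $\int\ip{e^a}{e^B}^{\tilde n}\nu(da)=\rho(n)\varphi(-B)$. Evaluating the two Gamma integrals, we get $\av{D_c}=\Gamma(-n)\Gamma(-\tilde n)\rho(n)J(c)$. Altogether,
\[
L\Lambda'(n)=\frac{J'(1)}{J(1)}+\frac{n+\tilde n}2-\frac L{24}.
\]
Comparing this with \eqref{Eq.HF} proves (b).

\subsection{Cumulants}\label{S3.3}
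We use the standard spectral method for products of positive random operators \cite{HH01}. For probability measures on $[0,L]$, let $d(\mu,\mu')$ be the essential oscillation of $\log(d\mu/d\mu')$, with $d=\infty$ for inequivalent measures. Let $\mathrm{Lip}$ be the Banach algebra of bounded Borel functions that are Lipschitz for $\min(d,1)$. For $n\in\mathbb C$, set
\[
\mathcal T_nG(\mu)=\E\big[\ip{\cG\mu}1^n\,G\big(\cG\mu/\ip{\cG\mu}1\big)\big].
\]
The function $\mu\mapsto\log\ip{\cG\mu}1$ has norm at most $C(1+\log|\cG^*1|_*)$ in $\mathrm{Lip}$. This bound has all exponential moments by (S4) and Lemma \ref{Lem.Moments}. Since $\cG$ does not increase $d$, the family $\mathcal T_n$ is entire.

By (S4), the image of $\cG$ has a finite $d$-diameter $\Delta$. By Birkhoff's theorem \cite{Bir57}, $\cG$ contracts $d$ by the factor $\tanh(\Delta/4)<1$. With $\Delta_i$ independent copies of $\Delta$, the operator $\mathcal T_0^N$ therefore multiplies Lipschitz constants by at most
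\[
\E\min\Big(1,(1+\Delta_1)\prod_{i=2}^N\tanh(\Delta_i/4)\Big),
\]
which tends to $0$. Thus $1$ is a simple dominant eigenvalue of $\mathcal T_0$. For $n$ in a small complex disc, $\mathcal T_n$ then has an analytic dominant eigenvalue $e^{\beta(n)}$ with $\beta(0)=0$, and $\|\mathcal T_n^N\|\le C|e^{N\beta(n)}|$.

Put $N=\lfloor t\rfloor$. By (S4), we have $\E[Z^f_t(x)^n]=\mathcal T_n^NG(\delta_x)$ for $G(\mu)=\E\ip\mu{Z^f_{t-N}}^n$, and $G$ is bounded in $\mathrm{Lip}$ uniformly in $t$. So $e^{-t\beta(n)}\E[e^{nh_t(x)}]$ is analytic and bounded in the disc, uniformly in $t$, and equals $1$ at $n=0$. On a smaller fixed disc it is within $1/2$ of $1$. There, $\log\E[e^{nh_t(x)}]=t\beta(n)+O(1)$, and hence $\beta=\Lambda$. Cauchy's estimates give the last claim in (a).\hfill$\square$

\section{Line ensembles with increasing pressure}\label{S4}
From now on $u,v>0$. We introduce a partition function of $k$ curves and evaluate it in two ways. The parameter $\ep>0$ in this section is unrelated to the one in Section \ref{S2}.

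\begin{definition}\label{Def.Stack}
For even $k$ and $\vec x\in\R^k$, put
\[
F_u(\vec x)=\exp\Big(-u\sum_{i=1}^k(-1)^{i-1}x_i-\ep\sum_{i=1}^kx_i-e^{-x_k}\Big),
\]
\[
\cZ_k=\int F_u(\vec b(0))\,F_v(\vec b(L))\exp\Big(-\sum_{i=1}^{k-1}\int_0^Le^{b_{i+1}-b_i}\Big)\prod_{i=1}^k\WW(db_i).
\]
\end{definition}
The alternating term is the pair interaction of \cite{DS25}, and it corresponds to that of \cite{DDY26} with $c=e^{-u}$. The term with $\ep$ presses all curves down, and the last term supports the lowest curve.

\subsection{Transfer operator asymptotics}\label{S4.1}
\begin{proposition}\label{Prop.Chain}
The quantity $\cZ_k$ is finite. There is $s_0>0$ such that if $\ep\to0$ and $2\ep k\to s\in(0,s_0)$, then
\[
4\ep\log\cZ_k\to\int_0^s\log\big(\Gamma(r)\Gamma(r+u+v)\rho(-r)\big)\,dr .
\]
\end{proposition}
\begin{proof}
Write $b_i=-y_i+(-1)^{i-1}a_i$ with $a_i\in\mathcal C$, and integrate over $y_1,\dots,y_k$ in this order. The $i$-th integral is a Gamma integral with exponent $s_i=2\ep i+(u+v)\mathbf 1\{i\text{ odd}\}$. Let $\mathsf M$ be multiplication by $e^{\ep a(L)}$, and put
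\[
\sK_j=\mathsf M\,\sB_{-4\ep j-2\ep}\,\mathsf M^{-1}\sA_{-4\ep j},\qquad \sK(r)=\sB_{-r}\sA_{-r}.
\]
Using $\sA_0\varphi_0=1$, we obtain
\begin{equation}\label{Eq.Chain}
\cZ_k=\prod_{i=1}^k\Gamma(s_i)\cdot\int\big(1+e^{a(L)}\big)^{-2\ep k}\,\big(\sK_{k/2-1}\cdots\sK_0\,\varphi_0\big)(a)\,\mm(da).
\end{equation}
All $\sK_j$ are Hilbert--Schmidt, so $\cZ_k<\infty$. Also $\|\sK_j-\sK(4\ep j)\|=O(\ep)$ when $4\ep j$ is bounded.

Let $\mathcal O$ be the set of $\chi\in L^2(\mm)$ with $\int\chi\,d\mm=1$ and $\|\chi-\varphi_0\|_2\le1$. Consider the map $\chi\mapsto\sK\chi/\int\sK\chi\,d\mm$ on $\mathcal O$. For $\sK=\sK(0)$ it is constant and equal to $\varphi_0$. For $\sK$ in a small neighborhood of $\sK(0)$, it therefore maps $\mathcal O$ to itself, is $\frac12$-Lipschitz in $\chi$, and is Lipschitz in $\sK$. For $\sK=\sK(r)$ with $r$ small, its fixed point is $\varphi_{-r}$.

Let $\chi_j$ be $\sK_{j-1}\cdots\sK_0\varphi_0$, normalized to have integral one. If $s_0$ is small, then
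\[
\|\chi_{j+1}-\varphi_{-4\ep(j+1)}\|_2\le\tfrac12\|\chi_j-\varphi_{-4\ep j}\|_2+O(\ep).
\]
Thus $\chi_j=\varphi_{-4\ep j}+O(\ep)$ and $\int\sK_j\chi_j\,d\mm=\rho(-4\ep j)+O(\ep)$, uniformly in $j\le k/2$. The integral in \eqref{Eq.Chain} is then comparable to $\prod_{j<k/2}\rho(-4\ep j)$, and the claim is the convergence of a Riemann sum.
\end{proof}

\subsection{An integral formula}\label{S4.2}
Let $\mathcal K_\nu(\vec x)$, for $\nu\in\mathbb C^k$, be the $\mathfrak{gl}_k$ Whittaker function in logarithmic variables, normalized as in \cite{OSZ14}. For $k=1$ it is $e^{-\nu x}$. Let $e^{t\mathsf H}$ be the Feynman--Kac semigroup of $\mathsf H=\frac12\Delta-\sum_{i<k}e^{x_{i+1}-x_i}$. We need the following facts; see \cite{OC12} and \cite[Sections 2, 3 and 5]{OSZ14}.
\begin{enumerate}
\item[(W1)] For $\lambda\in\R^k$, we have $|\mathcal K_{\im\lambda}|\le\mathcal K_0$, $\overline{\mathcal K_{\im\lambda}}=\mathcal K_{-\im\lambda}$ and $e^{t\mathsf H}\mathcal K_{\im\lambda}=e^{-t|\lambda|^2/2}\mathcal K_{\im\lambda}$. Adding $\ep$ to each $\nu_i$ multiplies $\mathcal K_\nu$ by $e^{-\ep\sum x_i}$.
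\item[(W2)] The map $F\mapsto\int F\mathcal K_{\im\lambda}\,d\vec x$ is an isometry from $L^2(\R^k)$ into $L^2$ of the measure
\[
\frac1{k!}\prod_{i<j}|\Gamma(\im\lambda_i-\im\lambda_j)|^{-2}\prod_i\frac{d\lambda_i}{2\pi}.
\]
\item[(W3)] If $\Real\nu_i>0$ and $\Real\nu_i'>0$ for all $i$, then Stade's identities hold, with absolute convergence:
\begin{align*}
\int e^{-u\sum(-1)^{i-1}x_i-e^{-x_k}}\,\mathcal K_\nu\,d\vec x&=\prod_i\Gamma(u+\nu_i)\prod_{i<j}\Gamma(\nu_i+\nu_j),\\
\int e^{-e^{-x_k}}\,\mathcal K_\nu\mathcal K_{\nu'}\,d\vec x&=\prod_{i,j}\Gamma(\nu_i+\nu_j').
\end{align*}
\end{enumerate}

\begin{proposition}\label{Prop.Integral}
We have
\begin{equation}\label{Eq.Integral}
\cZ_k=\frac1{k!}\int_{\R^k}\prod_{i<j}\left|\frac{\Gamma(2\ep+\im\lambda_i+\im\lambda_j)}{\Gamma(\im\lambda_i-\im\lambda_j)}\right|^2\prod_ie^{-L\lambda_i^2/2}\,\Gamma(u+\ep+\im\lambda_i)\,\Gamma(v+\ep-\im\lambda_i)\frac{d\lambda_i}{2\pi}.
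\end{equation}
\end{proposition}
\begin{proof}
The semigroup has a symmetric positive kernel, so $\cZ_k=\int(e^{L\mathsf H/2}F_u)(e^{L\mathsf H/2}F_v)\,d\vec x$. The function $F_u$ need not be square integrable. However, $e^{L\mathsf H/2}F_u$ is, by the finiteness in Proposition \ref{Prop.Chain} with $v=u$. By (W1), (W3) and Fubini's theorem, its transform converges absolutely and equals
\[
e^{-L|\lambda|^2/4}\prod_i\Gamma(u+\ep+\im\lambda_i)\prod_{i<j}\Gamma(2\ep+\im\lambda_i+\im\lambda_j).
\]
The same holds for $v$, and (W2) gives \eqref{Eq.Integral}.
\end{proof}

\subsection{The Pfaffian part}\label{S4.3}
As $\ep\to0$, the singular part of \eqref{Eq.Integral} is described by
\begin{equation}\label{Eq.Xi}
\Xi(w)=\sum_{k\text{ even}}\frac1{k!}\int_{\R^k}\prod_{i<j}\frac{(\lambda_i-\lambda_j)^2}{4\ep^2+(\lambda_i+\lambda_j)^2}\prod_iw(\lambda_i)\frac{d\lambda_i}{2\pi}.
\end{equation}
Write $\hat a(y)=[e^{-\im\lambda y}a]$, and put $\ell(W)=\int_0^W t^{-1}\log(1+t)\,dt$.

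\begin{lemma}\label{Lem.Szego}
Let $\eta\le1/4$ and $w\geq0$. Suppose that for $d=0,1,2$ the function $a=\lambda^dw$ is continuous and integrable, with $|\hat a(y)|\le\eta(1+|y|)^{-3}$. Then, for an absolute constant $C$ and all $\ep>0$,
\[
\Big|\log\Xi(w)-\frac1{8\ep}\big[\ell\big(4\lambda^2w(\lambda)w(-\lambda)\big)\big]\Big|\le C\eta^2 .
\]
\end{lemma}
\begin{proof}
Let $S(\lambda,\lambda')=\frac{\im(\lambda-\lambda')}{2\ep+\im(\lambda+\lambda')}$. By Schur's Pfaffian identity, the double product in \eqref{Eq.Xi} equals $\Pf(S(\lambda_i,\lambda_j))\Pf(\bar S(\lambda_i,\lambda_j))$. The union of two perfect matchings is a disjoint union of even cycles. This gives the standard expansion
\[
\log\Xi(w)=-\frac12\sum_{j\geq1}\frac1j\operatorname{tr}(Sw\bar Sw)^j
\]
as a power series in a scalar multiple of $w$, where the trace denotes the cyclic integral. Change the sign of every second variable. With indices modulo $2j$ and alternating signs $\pm$, we get
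\begin{equation}\label{Eq.Cycles}
\log\Xi(w)=\frac12\sum_{j\geq1}\frac{(-1)^{j-1}}j\int\prod_{l=1}^{2j}\frac{(\lambda_l+\lambda_{l+1})\,w(\pm\lambda_l)}{2\ep+\im(\lambda_l-\lambda_{l+1})}\frac{d\lambda_l}{2\pi}.
\end{equation}

We estimate the cyclic integrals by Kac's argument \cite{Kac54}. If $a_1,\dots,a_N$ obey the bound in the lemma, then
\[
I:=\int\prod_{l=1}^N\frac{a_l(\lambda_l)}{2\ep+\im(\lambda_l-\lambda_{l+1})}\frac{d\lambda_l}{2\pi}=\int_{\R_+^N}e^{-2\ep\sum y_l}\prod_{l=1}^N\hat a_l(y_l-y_{l-1})\,dy .
\]
Fix the differences $d_l=y_l-y_{l-1}$ and integrate over $\min_ly_l$. This produces
\[
\frac{1}{2\ep N}\exp\Big(-2\ep\sum_l\big(y_l-\min_iy_i\big)\Big),
\]
which is within $\sum_l|d_l|$ of $(2\ep N)^{-1}$. The norms $\|\hat a_l\|_1$, $\|y\hat a_l\|_1$ and $\|\hat a_l\|_\infty$ are at most $\eta$. Integrating over the hyperplane $\sum d_l=0$ therefore gives
\begin{equation}\label{Eq.Kac}
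\Big|I-\frac1{2\ep N}\Big[\prod_la_l\Big]\Big|\le N\eta^N .
\end{equation}
Expanding the numerator in the $j$-th term of \eqref{Eq.Cycles} yields $4^j$ such integrals with $N=2j$. In each of them, $\prod_la_l=(\lambda^2w(\lambda)w(-\lambda))^j$. The main terms sum to the expression in the lemma, and the errors sum to at most $\sum_{j\ge1}(2\eta)^{2j}$. The same bounds show that the power series has radius of convergence greater than one, so \eqref{Eq.Cycles} holds as an equality of numbers.
\end{proof}

\section{Proofs of Theorem \ref{Thm.TBA} and Corollary \ref{Cor.LargeL}}\label{S5}
We first solve \eqref{Eq.TBA} for small $z$ and use the solution to analyze \eqref{Eq.Integral}. We then pass to all $s>0$ by analytic continuation.

\subsection{The equation for small $z$}\label{S5.1}
The function $\kk$ is even, grows logarithmically, and has bounded derivatives of every positive order. Put $g_\alpha(\lambda)=\log|\Gamma(1+\alpha+\im\lambda)|^2$, $\mathsf c_t(\lambda)=1-\cos t\lambda$ and $\mathsf s_t(\lambda)=\sin t\lambda$. The classical integral formulas for $\log\Gamma$ and its derivative give
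\begin{equation}\label{Eq.Levy}
g_\alpha=g_\alpha(0)-2\int_0^\infty\frac{e^{-\alpha t}\,\mathsf c_t}{t(e^t-1)}dt,\qquad \kk=\kk(0)+2\int_0^\infty\frac{\mathsf c_t}{e^t-1}dt .
\end{equation}
Also $g_{2\ep}-g_0=2\ep\kk+O(\ep^2)$ uniformly on $\R$. For a signed measure $X$ with finite first moment, write $X(\chi)=\int\chi\,dX$. Then \eqref{Eq.Levy} gives
\begin{equation}\label{Eq.NegDef}
\iint\kk(\lambda-\lambda')X(d\lambda)X(d\lambda')=X(1)\,X(2\kk-\kk(0))-2\int_0^\infty\frac{X(\mathsf c_t)^2+X(\mathsf s_t)^2}{e^t-1}dt .
\end{equation}

Let $\mathcal B$ be the Banach space of even continuous functions with norm $\sup|F(\lambda)|/(1+|\lambda|)$. Put $U_{z,F}=\frac12\log(1+z\Psi e^{2F})$. Because $\Psi$ has Gaussian decay, the map $F\mapsto\kk*U_{z,F}$ is analytic and of size $O(|z|)$ on the complex unit ball of $\mathcal B$ when $z$ is small. It therefore has a unique fixed point $F$ in that ball, which is analytic in $(z,L)$. The function $U=U_{z,F}$ solves the first equation in \eqref{Eq.TBA}. Moreover $s(z):=[U]=\frac12[\Psi]z+O(z^2)$, so $s$ is a local analytic coordinate at $z=0$. Define
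\[
W=z\Psi e^{2\kk*U},\qquad Y(z,L)=\tfrac12[\ell(W)]-[U\,(\kk*U)] .
\]
Since $W\ell'(W)=2U$, the terms involving derivatives of $U$ cancel when we differentiate $Y$. Thus
\begin{equation}\label{Eq.YDer}
z\,\partial_zY=s(z),\qquad \partial_LY=-[\lambda^2U].
\end{equation}

\subsection{Asymptotics of the integral}\label{S5.2}
\begin{proposition}\label{Prop.Asymptotics}
Let $z>0$ be small enough and put $s=s(z)$. Let $\mathcal I_\ep$ be the set of even $k$ with $|k-s/(2\ep)|\le\ep^{-1/2}$. Then
\[
\lim_{\ep\to0}4\ep\log\sum_{k\in\mathcal I_\ep}z^{k/2}\cZ_k=Y(z,L).
\]
\end{proposition}
\begin{proof}
The proof has three steps. Constants may depend on $u,v,L$, but not on $z$ or $\ep$.\smallskip

{\bf Step 1. A reference point process.} Define
\[
w(\lambda)=z^{1/2}\,e^{-L\lambda^2/2+(\kk*U)(\lambda)}\,\frac{|\Gamma(u+\im\lambda)\Gamma(v+\im\lambda)|}{|\Gamma(1+2\im\lambda)|}.
\]
This function is even and positive, and $4\lambda^2w^2=W$. Let $\E_\ep$ be the expectation for the random configuration $(\lambda_1,\dots,\lambda_k)$ whose law is given by the terms of \eqref{Eq.Xi}, divided by $\Xi(w)$. Put
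\[
X=\sum_i\delta_{\lambda_i}-\frac1{2\ep}\,U(\lambda)\frac{d\lambda}{2\pi},\qquad \|\chi\|_3=|\chi(0)|+\sum_{i=1}^3\sup|\chi^{(i)}| .
\]
Fix $K\geq1$, and let $\chi$ be real with $\|\chi\|_3\le K$. Three integrations by parts show that $we^\chi$ satisfies the hypothesis of Lemma \ref{Lem.Szego} with $\eta=C_Kz^{1/2}$, once $z$ is small in terms of $K$. If $\chi_e$ is the even part of $\chi$, then
\[
\log\E_\ep e^{X(\chi)}=\frac1{8\ep}\Big[\ell(We^{2\chi_e})-\ell(W)-2\chi_e\log(1+W)\Big]+O_K(z).
\]
By Taylor's theorem, the function in brackets is at most $2\chi_e^2We^{2|\chi_e|}$ in absolute value. Consequently, for $\ep\leq1$,
\begin{equation}\label{Eq.ExpMom}
\log\E_\ep e^{\sqrt\ep X(\chi)}=O_K(z),\qquad\text{and}\qquad\log\E_\ep e^{X(\chi)}=O_K(z)\ \text{ if $\chi$ is odd}.
\end{equation}
Apply this to $\pm\chi/\|\chi\|_3$ and use $y^2\le e^y+e^{-y}-2$. We get
\begin{equation}\label{Eq.Var}
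\ep\,\E_\ep X(\chi)^2\le Cz\|\chi\|_3^2,\qquad\text{and}\qquad\E_\ep X(\chi)^2\le Cz\|\chi\|_3^2\ \text{ if $\chi$ is odd}.
\end{equation}

{\bf Step 2. Change of measure.} The double product in \eqref{Eq.Integral} equals the one in \eqref{Eq.Xi} times the exponential of
\[
\frac12\sum_{i,j}\big(g_{2\ep}(\lambda_i+\lambda_j)-g_{2\ep}(\lambda_i-\lambda_j)\big)+\frac12\sum_{i,j}(g_{2\ep}-g_0)(\lambda_i-\lambda_j)-\frac12\sum_ig_{2\ep}(2\lambda_i).
\]
By \eqref{Eq.Levy} and the evenness of $U$, the first term equals
\[
-V_1:=-2\int_0^\infty\frac{e^{-2\ep t}X(\mathsf s_t)^2}{t(e^t-1)}dt .
\]
The second term equals
\[
\sum_i(\kk*U)(\lambda_i)-\frac{[U(\kk*U)]}{4\ep}+V_2+O(\ep^2k^2),\qquad V_2:=\ep\iint\kk(\lambda-\lambda')X(d\lambda)X(d\lambda').
\]
We combine the third term with the single product in \eqref{Eq.Integral}. Let $\vartheta(\lambda)$ be the continuous argument of $\Gamma(u+\im\lambda)\Gamma(v-\im\lambda)$ with $\vartheta(0)=0$. It is odd, and $\|\vartheta\|_3<\infty$. Put $\varrho(\lambda)=(1+\lambda^2)^{1/2}$. Removing $\ep$ from the arguments of these one-body Gamma factors changes their logarithm by $O(\ep\varrho(\lambda_i))$. Therefore
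\begin{equation}\label{Eq.Change}
\sum_{k\in\mathcal I_\ep}z^{k/2}\cZ_k=\Xi(w)\,e^{-[U(\kk*U)]/(4\ep)}\;\E_\ep\big[\mathbf 1_Ae^{V}\big],\qquad V=\im X(\vartheta)-V_1+V_2+V_3,
\end{equation}
where $A=\{\sqrt\ep\,|X(1)|\le1\}$ and $|V_3|\le C\ep^2k^2+C\ep\sum_i\varrho(\lambda_i)$. On $A$ we have $\ep k\le s/2+\sqrt\ep$. Since $[\varrho U]=O(z)$, it follows that $|V_3|\le C(z+\ep+\ep|X(\varrho)|)$ on $A$.\smallskip

{\bf Step 3. The remaining expectation.} We have $V_1\geq0$, and the integral over $t$ in \eqref{Eq.NegDef} is non-negative. Hence on $A$,
\[
\Real V\le C+C\sqrt\ep\,\big(|X(\kk)|+|X(\varrho)|\big).
\]
By \eqref{Eq.ExpMom} with a large fixed $K$, the variables $\mathbf 1_Ae^V$ are bounded in $L^2$ for all small $z$ and $\ep$.

Next, $\|\mathsf c_t\|_3+\|\mathsf s_t\|_3\le C(t+t^3)$. Thus \eqref{Eq.Var} and \eqref{Eq.NegDef} give
\[
\E_\ep\mathbf 1_{A^c}\le Cz,\qquad \E_\ep\big[\mathbf 1_A|V|\big]\le C(z^{1/2}+\ep).
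\]
So $\mathbf 1_Ae^V\to1$ in probability as $(z,\ep)\to(0,0)$, and hence also in $L^1$. In particular, there are $z_0,\ep_0>0$ such that the expectation in \eqref{Eq.Change} has modulus in $[1/2,2]$ whenever $z<z_0$ and $\ep<\ep_0$. By Lemma \ref{Lem.Szego}, we have $4\ep\log\Xi(w)\to\frac12[\ell(W)]$. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{Thm.TBA}}\label{S5.3}
We argue in three steps.\smallskip

{\bf Step 1. Small $s$.} The set $\mathcal I_\ep$ has $O(\ep^{-1/2})$ elements, and $2\ep k\to s$ uniformly on it. Propositions \ref{Prop.Chain} and \ref{Prop.Asymptotics} therefore give, for small $z>0$ and $s=s(z)$,
\begin{equation}\label{Eq.Match}
Y(z,L)=s\log z+\int_0^s\log\big(\Gamma(r)\Gamma(r+u+v)\rho(-r,L)\big)\,dr .
\end{equation}
The smallness thresholds are locally uniform in $L$. Differentiate \eqref{Eq.Match} in $z$ and use \eqref{Eq.YDer} together with $s'(z)>0$. This gives $z\,\Gamma(s)\Gamma(s+u+v)\rho(-s)=1$. Now differentiate \eqref{Eq.Match} in $L$ at fixed $z$. The coefficient of $\partial_Ls$ vanishes by what we just proved, so \eqref{Eq.YDer} and \eqref{Eq.Main} give
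\[
-[\lambda^2U]=\int_0^s\partial_L\log\rho(-r,L)\,dr=-2\Lambda(-s)+\frac s{12}.
\]
This proves \eqref{Eq.TBAFormula} for small $s>0$. By analyticity it holds for all small $|s|$.\smallskip

{\bf Step 2. Uniqueness.} Let $(z_1,U_1)$ and $(z_2,U_2)$ be solutions with the same $s>0$. Put $W_i=z_i\Psi e^{2\kk*U_i}$ and $\delta U=U_1-U_2$. Since $[\delta U]=0$, identity \eqref{Eq.NegDef} gives
\[
\big[\delta U\log(W_1/W_2)\big]=2\big[\delta U\,(\kk*\delta U)\big]\le0 .
\]
The integrand on the left is non-negative, and it vanishes only where $U_1=U_2$. Hence the two solutions coincide.\smallskip

{\bf Step 3. Continuation.} View \eqref{Eq.TBA} as the system $F-\kk*U_{z,F}=0$, $[U_{z,F}]=s$ for $(F,\log z)\in\mathcal B\times\R$. It is real-analytic, and its linearization at a solution is
\[
(\delta F,\delta\gamma)\mapsto\big(\delta F-\kk*\delta U,\ [\delta U]\big),\qquad\delta U=\frac{W}{2(1+W)}(\delta\gamma+2\delta F).
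\]
This is a compact perturbation of the identity. If the image of $(\delta F,\delta\gamma)$ is zero, then
\[
0\le[\delta U(\delta\gamma+2\delta F)]=2[\delta U(\kk*\delta U)]\le0 .
\]
This forces $\delta U=0$, and then $\delta F=0$ and $\delta\gamma=0$. The linearization is therefore invertible. By the implicit function theorem, every solution lies on a local branch that is analytic in $s$.

Suppose that the branch from Step 1 exists on $(0,s_1)$ with $s_1<\infty$. By analyticity, \eqref{Eq.TBAFormula} holds on this interval. As $s\uparrow s_1$, it follows that $z$ has a positive finite limit and that $[(1+\lambda^2)U]$ stays bounded. The functions $F=\kk*U$ are then uniformly Lipschitz and bounded by $C\log(2+|\lambda|)$, so they are precompact in $\mathcal B$. A limit point gives a solution at $s_1$. By Step 2, the local branch through it extends ours. Hence the branch exists for all $s>0$.\hfill$\square$

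\subsection{Proof of Corollary \ref{Cor.LargeL}}\label{S5.4}
Put $z=\zeta L/(4\Gamma(u)^2\Gamma(v)^2)$, with $\zeta$ in a compact subset of $\mathbb C\setminus(-\infty,-e]$. As $L\to\infty$, we have $z\Psi(y/\sqrt L)\to\zeta y^2e^{-y^2}$ uniformly, with a bound $Ce^{-y^2/2}$. The map $F\mapsto\kk*U_{z,F}$ is then analytic and of size $O(L^{-1/2})$ on a complex ball in $\mathcal B$ whose radius does not depend on $L$. It has a fixed point of norm $O(L^{-1/2})$, which is analytic in $\zeta$. By uniqueness, this gives the solution of Theorem \ref{Thm.TBA} for $\zeta>0$, and hence also near $\zeta=0$.

By dominated convergence, $L^{1/2}[U]$ and $\frac12L^{3/2}[\lambda^2U]$ converge to the two integrals in \eqref{Eq.LM}, locally uniformly in complex $\zeta$. The first of these integrals has a positive derivative on $[0,\infty)$ and maps this interval onto itself. The inverse functions therefore converge uniformly in a complex neighborhood of each $\sigma\geq0$. The corollary follows from \eqref{Eq.TBAFormula} and Cauchy's estimates.\hfill$\square$

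\section{Proof of Theorem \ref{Thm.Periodic}}\label{S6}
Facts (S1)--(S4) hold on the circle; see \cite{GK24}. We go through the preceding sections and record each change. Here $u=v=\kappa=0$ and $\tilde n=n$.\smallskip

{\bf Step 1. Sections \ref{S2} and \ref{S3}.} We replace $e^{ub(0)+vb(L)}$ by $\delta(b(L)-b(0))$. Thus $\WW$ becomes the image of $dy\,\mm(dB)$, and we use $\mm(db)$ in place of $e^{vb(L)}\mathbf P(db)$ in the definition of $\cQ$. Explicitly,
\[
\Theta_j(x,r)=e^{-r^2/(2L)}\int dy\int e^{jb(x)}\,\cE\big(b+r\mathbf 1_{(x,L]}\big)\,\mm(dB),\qquad b(x')=y+B(x')-rx'/L,
\]
where $\cE$ has no boundary factor.

The proofs of \eqref{Eq.ODE} and \eqref{Eq.Interp} apply when the boundary factor is any smooth compactly supported function of $b(L)-b(0)$. Conditioning on this increment, we may let that function tend to $\delta$ in the integrated forms of the two identities. So both remain valid, and $D_c$ now contains the extra factor $c^{-1/2}$ from the density of the increment.

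A translation in $y$ shows that $\Theta_j(0,r)=\Theta_j(L,r)$, which replaces \eqref{Eq.BC}. Hence $\Theta_{\pm1}$ satisfy periodic boundary conditions, and \eqref{Eq.Key} holds with $\kappa=0$. The rest of Sections \ref{S2} and \ref{S3} applies with $\mm$ as the reference measure, $M=1$, and $J(c)=c^{-1/2}\int(\varphi\psi)(\sqrt c\,h)\,\mm(dh)$. In \eqref{Eq.HF}, each of the two factors $c^{-1/2}$ from the scaling of $\mm$ is absorbed in one copy of $J'(1)$. This proves (a)--(c).\smallskip

{\bf Step 2. Section \ref{S4}.} For every $k\geq1$, define
\[
\cZ_k=\int e^{-2\ep\sum x_i-e^{-x_k}}\,e^{L\mathsf H}(\vec x,\vec x)\,d\vec x .
\]
The proof of Proposition \ref{Prop.Chain} applies with $s_i=2\ep i$ and $\mathsf M=1$, and without the factor $(1+e^{a(L)})^{-2\ep k}$. For odd $k$ there is one more operator, which changes the integral by a bounded factor. The limit is $\int_0^s\log(\Gamma(r)^2\rho(-r))dr$.

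Apply (W2) to the function $e^{L\mathsf H/2}(\vec x,\cdot)$ to express $e^{L\mathsf H}(\vec x,\vec x)$, and then use the second identity in (W3). Together with the Cauchy determinant formula, this gives
\[
\cZ_k=\frac1{k!}\int_{\R^k}\det\Big(\frac1{2\ep+\im(\lambda_i-\lambda_j)}\Big)\exp\Big(\frac12\sum_{i,j}(g_{2\ep}-g_0)(\lambda_i-\lambda_j)\Big)\prod_ie^{-L\lambda_i^2/2}\frac{d\lambda_i}{2\pi}.
\]
The determinant is non-negative. Define $\Xi(w)$ as in \eqref{Eq.Xi}, with this determinant in place of the double product and with the sum over all $k$. It is a Fredholm determinant, so its logarithm is $\sum_N(-1)^{N-1}I_N/N$, where $I_N$ is the integral in \eqref{Eq.Kac} with all $a_l=w$. Hence $\log\Xi(w)=\frac1{2\ep}[\ell(w)]+O(\eta)$.\smallskip

{\bf Step 3. Section \ref{S5}.} Take $w=ze^{-L\lambda^2/2+\kk*U}$, $U=\log(1+w)$ and $Y=2[\ell(w)]-[U(\kk*U)]$. Then $z\partial_zY=2s$ and $\partial_LY=-[\lambda^2U]$. The first bounds in \eqref{Eq.ExpMom} and \eqref{Eq.Var} follow as before. The bounds for odd $\chi$ are not needed, because $\vartheta$ and $V_1$ are absent. So Proposition \ref{Prop.Asymptotics} holds for the sum of $z^k\cZ_k$ over all $k$ with $|k-s/(2\ep)|\le\ep^{-1/2}$. In place of \eqref{Eq.Match} we get
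\[
Y(z,L)=2s\log z+\int_0^s\log\big(\Gamma(r)^2\rho(-r,L)\big)\,dr .
\]
Differentiating in $z$ and in $L$ gives $z\,\Gamma(s)\rho(-s)^{1/2}=1$ and $\Lambda(-s)=\frac s{24}+\frac12[\lambda^2U]$. Uniqueness and continuation are proved as in Section \ref{S5.3}, now with $\delta U=\frac{w}{1+w}(\delta\gamma+\delta F)$.\hfill$\square$

\begin{thebibliography}{BKWW23}
\bibitem[ACS26]{ACS26} A. Aggarwal, I. Corwin and D. Schmid, \emph{Periodic directed landscape}, arXiv:2607.18104.
\bibitem[Bar24]{Bar24} G. Barraquand, \emph{Integral formulas for two-layer Schur and Whittaker processes}, preprint, 2024.
\bibitem[BCD24]{BCD24} G. Barraquand, I. Corwin and S. Das, \emph{KPZ exponents for the half-space log-gamma polymer}, Probab. Theory Related Fields (2024).
\bibitem[BCY24]{BCY24} G. Barraquand, I. Corwin and Z. Yang, \emph{Stationary measures for integrable polymers on a strip}, Invent. Math. 237 (2024).
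\bibitem[BD00]{BD00} \'E. Brunet and B. Derrida, \emph{Probability distribution of the free energy of a directed polymer in a random medium}, Phys. Rev. E 61 (2000).
\bibitem[Bir57]{Bir57} G. Birkhoff, \emph{Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. 85 (1957).
\bibitem[BKWW23]{BKWW23} W. Bryc, A. Kuznetsov, Y. Wang and J. Weso{\l}owski, \emph{Markov processes related to the stationary measure for the open KPZ equation}, Probab. Theory Related Fields 185 (2023).
\bibitem[BLD22]{BLD22} G. Barraquand and P. Le Doussal, \emph{Steady state of the KPZ equation on an interval and Liouville quantum mechanics}, EPL 137 (2022).
\bibitem[BLD25]{BLD25} G. Barraquand and P. Le Doussal, \emph{Large time cumulants of the KPZ equation on an interval}, preprint, 2025.
\bibitem[BLL26]{BLL26} J. Baik, Y. Liao and Z. Liu, \emph{Periodic KPZ fixed point with general initial conditions}, arXiv:2603.01964.
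\bibitem[CK24]{CK24} I. Corwin and A. Knizel, \emph{Stationary measure for the open KPZ equation}, Comm. Pure Appl. Math. 77 (2024).
\bibitem[CN18]{CN18} N. Cramp\'e and R. I. Nepomechie, \emph{Equivalent T-Q relations and exact results for the open TASEP}, arXiv:1806.07748.
\bibitem[CS18]{CS18} I. Corwin and H. Shen, \emph{Open ASEP in the weakly asymmetric regime}, Comm. Pure Appl. Math. 71 (2018).
\bibitem[DDY26]{DDY26} S. Das, E. Dimitrov and Z. Yang, \emph{Pinning in non-critical half-space geometric last passage percolation}, arXiv:2603.24616.
\bibitem[DGK23]{DGK23} A. Dunlap, Y. Gu and T. Komorowski, \emph{Fluctuation exponents of the KPZ equation on a large torus}, Comm. Pure Appl. Math. 76 (2023).
\bibitem[DGR25]{DGR25} A. Dunlap, Y. Gu and T. Rosati, \emph{Invariant measures for the open KPZ equation: an analytic perspective}, preprint, 2025.
\bibitem[DL98]{DL98} B. Derrida and J. L. Lebowitz, \emph{Exact large deviation function in the asymmetric exclusion process}, Phys. Rev. Lett. 80 (1998).
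\bibitem[DS25]{DS25} S. Das and C. Serio, \emph{The half-space KPZ line ensemble and its scaling limit}, arXiv:2506.07939.
\bibitem[DSY26]{DSY26} E. Dimitrov, C. Serio and Z. Yang, \emph{The pinned half-space Airy line ensemble}, arXiv:2601.04546.
\bibitem[DT21]{DT21} S. Das and L.-C. Tsai, \emph{Fractional moments of the stochastic heat equation}, Ann. Inst. Henri Poincar\'e Probab. Stat. 57 (2021).
\bibitem[DZ98]{DZ98} A. Dembo and O. Zeitouni, \emph{Large deviations techniques and applications}, 2nd ed., Springer, 1998.
\bibitem[DZ26]{DZ26} D. Dauvergne and L. Zhang, \emph{The directed landscape in half-space}, arXiv:2604.10020.
\bibitem[GK24]{GK24} Y. Gu and T. Komorowski, \emph{KPZ on torus: Gaussian fluctuations}, Ann. Inst. Henri Poincar\'e Probab. Stat. 60 (2024).
\bibitem[GLMV12]{GLMV12} M. Gorissen, A. Lazarescu, K. Mallick and C. Vanderzande, \emph{Exact current statistics of the asymmetric simple exclusion process with open boundaries}, Phys. Rev. Lett. 109 (2012).
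\bibitem[GM22]{GM22} A. Guionnet and R. Memin, \emph{Large deviations for Gibbs ensembles of the classical Toda chain}, Electron. J. Probab. 27 (2022).
\bibitem[GQ24]{GQ24} Y. Gu and J. Quastel, \emph{Integration by parts and invariant measure for KPZ}, preprint, 2024.
\bibitem[HH01]{HH01} H. Hennion and L. Herv\'e, \emph{Limit theorems for Markov chains and stochastic properties of dynamical systems by quasi-compactness}, Lecture Notes in Math. 1766, Springer, 2001.
\bibitem[Kac54]{Kac54} M. Kac, \emph{Toeplitz matrices, translation kernels and a related problem in probability theory}, Duke Math. J. 21 (1954).
\bibitem[Kat76]{Kato} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.
\bibitem[Lin21]{Lin21} Y. Lin, \emph{Lyapunov exponents of the half-line SHE}, J. Stat. Phys. 183 (2021).
\bibitem[LM11]{LM11} A. Lazarescu and K. Mallick, \emph{An exact formula for the statistics of the current in the TASEP with open boundaries}, J. Phys. A 44 (2011).
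\bibitem[LP14]{LP14} A. Lazarescu and V. Pasquier, \emph{Bethe Ansatz and Q-operator for the open ASEP}, J. Phys. A 47 (2014).
\bibitem[Mue91]{Mue91} C. Mueller, \emph{On the support of solutions to the heat equation with noise}, Stochastics Stochastics Rep. 37 (1991).
\bibitem[NS10]{NS10} N. Nekrasov and S. Shatashvili, \emph{Quantization of integrable systems and four dimensional gauge theories}, XVIth International Congress on Mathematical Physics, World Scientific, 2010.
\bibitem[O'C12]{OC12} N. O'Connell, \emph{Directed polymers and the quantum Toda lattice}, Ann. Probab. 40 (2012).
\bibitem[OSZ14]{OSZ14} N. O'Connell, T. Sepp\"al\"ainen and N. Zygouras, \emph{Geometric RSK correspondence, Whittaker functions and symmetrized random polymers}, Invent. Math. 197 (2014).
\bibitem[Par19]{Par19} S. Parekh, \emph{The KPZ limit of ASEP with boundary}, Comm. Math. Phys. 365 (2019).
\bibitem[Par22]{Par22} S. Parekh, \emph{Ergodicity results for the open KPZ equation}, preprint, 2022.
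\bibitem[PG92]{PG92} V. Pasquier and M. Gaudin, \emph{The periodic Toda chain and a matrix generalization of the Bessel function recursion relations}, J. Phys. A 25 (1992).
\bibitem[Sch74]{Sch74} H. H. Schaefer, \emph{Banach lattices and positive operators}, Springer, 1974.
\bibitem[Spo20]{Spo20} H. Spohn, \emph{Generalized Gibbs ensembles of the classical Toda chain}, J. Stat. Phys. 180 (2020).
\bibitem[Wal86]{Wal86} J. B. Walsh, \emph{An introduction to stochastic partial differential equations}, Lecture Notes in Math. 1180, Springer, 1986.
\end{thebibliography}

\end{document}
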